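# Uniform stability and algebraic convergence for discrete anisotropic Calderón problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study discretizations of the Calderón problem in dimension $d\ge3$ when the unknown is an arbitrary smooth matrix-valued conductivity, equal to the identity outside a ball. We first prove that the finite element Dirichlet-to-Neumann map on any shape-regular mesh determines the conductivity, up to a change of variables, with a logarithmic modulus independent of the mesh size $h$ and a remainder $h^\theta$, for any $\theta<1$. We then construct discrete inverse problems which converge to the continuous one at any prescribed algebraic rate. From data known to $O(N)$ digits, at most $N$ linear least-squares problems with $O(N^{5d})$ unknowns return the conductivity with error $O(N^{-k})$. Complex Geometric Optics solutions are not available in this setting. They are replaced by a Carleman estimate with an operator-valued weight, valid for every smooth conductivity.

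# 1. Introduction

The Calderón problem [6] asks for the conductivity of a body, given the currents that all possible voltages produce on its boundary.

Let $\Omega$ be the unit ball of $\mathbb R^d$, $d\ge3$, and let $\sigma$ be a field of symmetric positive definite matrices. The Dirichlet-to-Neumann (DtN) map $\Lambda[\sigma]:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ sends $f$ to $\sigma\nabla u\cdot n$, where

$$L_\sigma u:=\operatorname{div}(\sigma\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega .$$

If a diffeomorphism $\Phi$ fixes the boundary, then $\sigma$ and

$$\Phi^*\sigma=\det(D\Phi)\,D\Phi^{-1}(\sigma\circ\Phi)D\Phi^{-T}$$

have the same DtN map, because $L_{\Phi^*\sigma}(u\circ\Phi)=\det(D\Phi)(L_\sigma u)\circ\Phi$.

For scalar conductivities, Complex Geometric Optics (CGO) solutions give uniqueness [23], reconstruction [20] and logarithmic stability [1]. In classes of finite smoothness the logarithm cannot be avoided [18]. These solutions require limiting Carleman weights, which exist only in special geometries [9], and the anisotropic problem remained open long after its analytic case [15]. Local rigidity near Euclidean and conformally Euclidean metrics was obtained recently in [16, 19]. Uniqueness for all smooth metrics is proved in the preprint [21], and a formal verification is announced in [7].

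The study of discrete Calderón problems uniformly in the mesh size was initiated by Ervedoza and de Gournay [10], and continued in [14, 24, 17]. These works prove logarithmic estimates with a remainder which is a power of $h$. They allow rough unknowns, but the unknown is a zero order potential and the principal part is a known approximation of the Laplacian. The first open problem of [10] is the convergence of the discrete inverse problems to the continuous one. For the conductivity problem, Felisi and Rondi [11] prove convergence of minimizers of a discrete regularized functional. That functional is not convex, and the mesh size is a power of the noise level.

We answer two questions for general smooth anisotropic conductivities. Are the discrete problems uniformly stable, with an algebraic remainder? Can one compute from the continuous data discrete conductivities that converge at an algebraic rate? Both answers are positive (Theorems 2.1 and 2.2).

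Neither answer follows from the continuous theory. The consistency error of a scheme is a power of $h$, and a logarithmic stability estimate turns it into a power of $1/|\log h|$. An accuracy $\varepsilon$ would then require a mesh exponentially fine in a power of $1/\varepsilon$. The point of this article is that discretization errors are *local*, and that local errors are amplified only polynomially.

To measure locality, we attach to each point $x$ a norm on the space of *all* solutions, namely an $L^2$ norm whose weight decays exponentially at scale $1/R$ away from $x$. An error at $x$ depends linearly on the solution, and we measure it in the dual norm. These dual norms form an operator-valued Carleman weight, and the corresponding estimate (Theorem 3.2) needs no assumption on the geometry.

Several ideas come from earlier work.

- In [21], solutions of two equations are compared through local functionals, two powers of the scale are gained on functions vanishing to second order, and the scale is then shrunk by a bootstrap. We use the same pattern. The estimate in [21] is local, concerns densities on small spheres, and is applied to exactly equal data.
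- The use of solutions as coordinates and of their 2-jets follows [13].
- Our Carleman computation is modelled on Hörmander's $L^2$ method [12] and on Berndtsson's curvature formula [4]. Its last step is the absence of compactly supported conformal Killing tensors, see [8].
- The comparison of discrete and continuous solutions through a shifted equation is taken from Lü and Wang [17].
- The scheme combines regularized Gauss–Newton steps [2] with Carleman-weighted quadratic functionals, as used for waves in [3].

Section 2 defines the discrete problems and states the results. Section 3 proves the Carleman estimate, and Section 4 fixes the coordinates. The stability estimate is proved in Section 5 and the convergence in Section 6. Section 7 lists some remaining questions.

# 2. Definition of the discrete problems

## 2.1. Conductivities

All functions are real. We write $B_r$ for the ball of radius $r$ centred at $0$, so that $\Omega=B_1$, and we set $\Sigma=B_3\setminus\overline\Omega$. A *conductivity* is a smooth symmetric positive definite matrix field on $\mathbb R^d$ which equals $I$ outside $\Omega$. A family of conductivities is *bounded* if it is uniformly elliptic and bounded in every $C^j$. We denote by $\mathcal D$ the group of smooth diffeomorphisms of $\mathbb R^d$ equal to the identity outside $\Omega$.

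**Assumption 1** *The unknown belongs to a given bounded family $\mathcal B$.*

No smallness or structure is assumed inside $\Omega$.

## 2.2. The discrete DtN map

**Assumption 2** *The mesh is a conforming, locally finite triangulation of $\mathbb R^d$ by simplices of diameter at most $h\le1/2$. The ratio of diameter to inradius is bounded independently of $h$.*

Let $W_h\subset H^1(\mathbb R^d)$ be the space of continuous piecewise affine functions. Let $\Omega_h$ be the interior of the union of the simplices which meet $\Omega$, so that $\Omega\subset\Omega_h\subset B_{1+h}$. For $U\in W_h$, let $U^\sigma$ minimize $\int_{\Omega_h}\sigma\nabla V\cdot\nabla V$ among the $V\in W_h$ equal to $U$ outside $\Omega_h$. The discrete DtN map is defined by

$$\langle\Lambda_h[\sigma]U,V\rangle=\int_{\Omega_h}\sigma\nabla U^\sigma\cdot\nabla V .$$

This quantity depends only on the boundary values of $U$ and $V$. We write $\|\cdot\|_h$ for the supremum of such a form over $\|U\|_{H^1(\Omega_h)},\|V\|_{H^1(\Omega_h)}\le1$. It is the discrete $H^{1/2}\to H^{-1/2}$ norm, with trace norms defined as in [10].

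**Theorem 2.1** *Let Assumptions 1–2 hold, and let $0<\theta<1$ and $k\ge1$. There is $C$, independent of the mesh, with the following property. If $\sigma_1,\sigma_2\in\mathcal B$ and $\|\Lambda_h[\sigma_1]-\Lambda_h[\sigma_2]\|_h\le\delta\le1/2$, then for some $\Phi\in\mathcal D$*

$$\|\sigma_1-\Phi^*\sigma_2\|_{L^\infty}\le C\left(h^\theta+|\log\delta|^{-k}\right). \tag{2.1}$$

## 2.3. The discrete inverse problem for continuous data

We are now given an operator $\tilde\Lambda$ with $\|\tilde\Lambda-\Lambda[\sigma]\|_{H^{1/2}\to H^{-1/2}}\le\delta$, where $\delta$ is small. For an integer $N$ we set

$$h=N^{-2},\qquad m=N^3,\qquad r_R=4+\frac R{N+1}.$$

The scheme also involves parameters $s,\kappa,\lambda,m_0,m_1,R_0$ and a finite set $\mathcal F\subset\mathcal B$, all independent of $N$.

*Discrete spaces.* Let $V_h$ consist of the restrictions to $B_3$ of the tensor product splines of degree $s$ and class $C^{s-1}$ on the grid $h\mathbb Z^d$. We only use the existence of a linear quasi-interpolant $I_h$, see [5], such that

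$$|\nabla^j(f-I_hf)(x)|\le Ch^{s-j}\sup_{|y-x|\le Ch}|\nabla^sf(y)|,\qquad 0\le j\le s. \tag{2.2}$$

*Voltages.* Let $\mathcal P_m$ be the space of harmonic polynomials of degree at most $m$. A *field* is a linear map $p\mapsto v_p$ from $\mathcal P_m$ to functions, that is, a function $v$ with values in $\mathcal P_m^*\simeq\mathbb R^{\dim\mathcal P_m}$. The field $u[\sigma]$ is defined by $L_\sigma u_p=0$ in $B_5$ and $u_p=p$ on $\partial B_5$.

Outside $\Omega$ this field is given by the data. Let $\tilde u_p\in H^1(B_5\setminus\overline\Omega)$ be equal to $p$ on $\partial B_5$ and satisfy $\int\nabla\tilde u_p\cdot\nabla\phi+\langle\tilde\Lambda\tilde u_p,\phi\rangle=0$ for all $\phi$ vanishing on $\partial B_5$. The Lax–Milgram lemma and Caccioppoli's inequality give

$$\|\tilde u_p-u_p[\sigma]\|_{H^1(B_5\setminus\overline\Omega)}\le C\delta\|u_p[\sigma]\|_{L^2(B_2)} .\tag{2.3}$$

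*Weights.* Let $\varrho_\sigma$ be the distance of the metric $g_\sigma$, where

$$g_\sigma=\exp\big(2e^{\lambda|x|^2}\big)\,\sigma^{-1},\qquad\text{and let}\qquad w(t)=(1+t)^\kappa e^{-t}. \tag{2.4}$$

*Initialization.* Choose $\sigma_0\in\mathcal F$ minimizing $\|\Lambda[\sigma_0]-\tilde\Lambda\|$. Set

$$\sigma^{R_0}=\sigma_0,\qquad v^{R_0}_p=u_{p'}[\sigma_0]+p-p',$$

where $p'$ is the part of $p$ of degree at most $m_1$.

*Coordinates.* Fix a basis $(p_i)$ of $\mathcal P_{m_0}$ and let $\mathbf 1$ be the constant polynomial. Let $\operatorname{Ext}$ be Stein's extension operator from $\Sigma$ to $\mathbb R^d$, which is bounded on all Sobolev spaces $W^{j,q}$ [22]. Set

$$\mathcal Gv=\Big(v_{\mathbf 1},\ \sum_iv_{p_i}\nabla u_{p_i}[\sigma_0]\Big),\qquad u^\sharp=u[\sigma_0]+\operatorname{Ext}\big((\tilde u-u[\sigma_0])|_\Sigma\big). \tag{2.5}$$

*Iteration.* For $R=R_0,\dots,N$, let $\bar v$ be equal to $v^R$ in $\Omega$ and to $\tilde u$ outside. Form the Gram matrices

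$$\Gamma(x)=R^d\int_{B_{r_R}}w\big(R\varrho_{\sigma^R}(x,y)\big)\,\bar v(y)\bar v(y)^T\,dy,\qquad |\ell|^2_\Gamma=\ell^T\Gamma(x)^{-1}\ell .$$

Let $(\sigma^{R+1},v^{R+1})$ be any minimizer of the quadratic functional

$$\begin{aligned}J_R(\sigma',v)={}&\int_{B_3}\big|L_{\sigma^R}v+L_{\sigma'-\sigma^R}v^R\big|_\Gamma^2+\int_\Sigma\big(|v-\tilde u|_\Gamma^2+|\nabla(v-\tilde u)|^2_\Gamma\big)\\&+\|\mathcal G(v-u^\sharp)\|^2_{L^2(\Omega)}+\alpha_R^2\|\sigma'-I\|_{H^s}^2,\qquad\quad\alpha_R=R^{-(s+2)/3}.\end{aligned}\tag{2.6}$$

Here $v$ ranges over the fields with components in $V_h$, and $\sigma'-I$ over the symmetric matrices with entries in $V_h$ supported in $\overline B_2$.

**Theorem 2.2** *Let Assumption 1 hold and let $k\ge1$. One can choose the parameters, the set $\mathcal F$ and a constant $C$, depending only on $\mathcal B$ and $k$, so that the following holds. If $\sigma\in\mathcal B$, $N\ge R_0$ and $\delta\le e^{-CN}$, then the scheme is well defined, and for some $\Phi\in\mathcal D$*

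$$\|\sigma^{N+1}-\Phi^*\sigma\|_{C^1}\le N^{-k}=h^{k/2}. \tag{2.7}$$

Let us comment on these statements.

- Since $\dim\mathcal P_m=O(N^{3d-3})$, the scheme solves at most $N$ linear least-squares problems, each with $O(N^{5d})$ unknowns. The only non-convex step is the choice of $\sigma_0$ in a finite set that does not depend on the accuracy.
- Taking $N$ of the order of $|\log\delta|$ gives the error $C|\log\delta|^{-k}$ with a mesh size of the order of $|\log\delta|^{-2}$.
- The uniqueness theorem of [21] is used only in Proposition 4.2, to bring two conductivities within a fixed distance of each other. Without it, our proofs give Theorem 2.1 when $\|\sigma_1-\sigma_2\|_{L^\infty}\le c$, and Theorem 2.2 when a guess $\sigma_0\in\mathcal B$ with $\|\sigma-\sigma_0\|_{L^\infty}\le c$ is supplied. Here $c>0$ is independent of $h$ and $\delta$.

## 2.4. Notations

The constants $C,c>0$ are independent of $R,N,h,\delta$ and uniform on bounded families. We write $X\asymp Y$ for $cY\le X\le CY$, and $\langle t\rangle=1+|t|$.

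# 3. Carleman estimate

## 3.1. Statement of the estimate

In this section $\sigma$ ranges over a bounded family.

**Lemma 3.1** *If $\lambda$ is large, every $g_\sigma$ is complete and has nonpositive sectional curvature.*

**Proof** Completeness follows from $g_\sigma\ge cI$. Put $\vartheta=|x|^2$ and $f=e^{\lambda\vartheta}\ge1$, and compute in the metric $\sigma^{-1}$, whose curvature $K_0$ is bounded. For a plane $\Pi$, the formula for a conformal change gives

$$e^{2f}K(\Pi)=K_0(\Pi)-\operatorname{tr}_\Pi\nabla^2f-|\nabla_{\Pi^\perp}f|^2\le K_0(\Pi)-\lambda f\big(\operatorname{tr}_\Pi\nabla^2\vartheta+\lambda|\nabla\vartheta|^2\big).$$

The Hessian of $\vartheta$ is bounded, and it is positive definite near $0$. Elsewhere $|\nabla\vartheta|\ge c$. So the last bracket is at least $c$ for large $\lambda$. □

Fix such a $\lambda$ and write $g=g_\sigma$, $\varrho=\varrho_\sigma$. For $4\le r\le5$ and $x\in B_3$, set

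$$\|u\|_x^2=R^d\int_{B_r}w(R\varrho(x,y))\,u(y)^2\,dy .$$

If $\mathcal H$ is a closed subspace of $L^2(B_r)$, let $|\cdot|_x$ be the dual norm on $\mathcal H^*$. For $K:B_3\to\mathcal H^*$ we set

$$[K]^2=\int_{B_3}|K(x)|_x^2\,dx .$$

Since $\log w$ is Lipschitz, these norms change by a bounded factor if $x$ or $\varrho$ changes by $O(1/R)$, or if $R$ changes by $1$. We have $e^{-CR}\|u\|_{L^2}\le\|u\|_x\le CR^{d/2}\|u\|_{L^2}$. Interior estimates give

$$|\nabla^ju(x')|\le C_jR^j\|u\|_x\qquad\text{if }L_\sigma u=0,\ |x'-x|\le1/R. \tag{3.1}$$

The triangle inequality gives $w(R\varrho(x,y))\|u\|_y^2\le CR^{2\kappa}\|u\|_x^2$. Hence the function $Ku:y\mapsto K(y)u$, extended by zero outside $B_3$, satisfies

$$\|Ku\|_x\le CR^{\kappa+d/2}[K]\,\|u\|_x. \tag{3.2}$$

**Theorem 3.2** *There is $\kappa=\kappa(d)$ such that the following holds for large $R$. Let $Q$ be a linear operator on $L^2(B_r)$ with $\|Qu\|_x\le\|u\|_x$ for all $u$ and all $x\in B_3$. Let $\mathcal H=\{u\in L^2(B_r):L_\sigma u+Qu=0\}$. Then every $K\in H_0^2(B_3;\mathcal H^*)$ satisfies*

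$$R[K]+[\nabla K]+R^{-1}[\nabla^2K]\le C[L_\sigma K]. \tag{3.3}$$

## 3.2. An estimate in two variables

Until the end of Section 3, gradients and integrals refer to $g$. Write $\sigma=\omega^2\sqrt{\det g}\,g^{-1}$ with a scalar $\omega>0$. The Liouville transform reads

$$L_\sigma u=\omega\sqrt{\det g}\ L(\omega u),\qquad L=\Delta_g+q,\quad q=-\Delta_g\omega/\omega .$$

The manifold $(\mathbb R^d,g)$ is a Cartan–Hadamard manifold. Therefore $\varrho$ is convex on the product, $\Theta=\varrho^2/2$ is smooth, and $\varphi=\Theta(0,\cdot)$ satisfies $\nabla^2\varphi\ge g$.

Let $\Psi_1$ be smooth on $[0,\infty)$, with $\Psi_1''>0$, $\Psi_1(t)=t^2/2$ for $t\le1$, and $\Psi_1''(t)=t^{-2}$ for $t\ge2$. For large constants $\nu$ and $\tau$, to be fixed in this order, set

$$\Psi(t)=\nu^2\Psi_1(t/\nu),\qquad t=R\varrho(x,y),\qquad\psi(x,y)=\Psi(t)+\tau\varphi(x)+\tau\varphi(y).$$

The indices $1$ and $2$ refer to $x\in B_3$ and $y\in B_r$. Let $P_i=e^{-\psi}L_ie^\psi$. Then $P_i=S_i+A_i$ and $P_i^*=S_i-A_i$, where

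$$S_i=L_i+|\nabla_i\psi|^2,\qquad A_i=2\nabla_i\psi\cdot\nabla_i+\Delta_i\psi .$$

**Proposition 3.3** *One can choose $\nu=\nu(d)$ and $\tau$ so that, for large $R$, the following holds. If $f_1\in C_c^\infty(B_3;L^2(B_r))$ satisfies $P_2f_1=0$, and if $f_2\in L^2(B_3;H_0^2(B_r))$, then in $L^2(B_3\times B_r)$*

$$R\big(\|f_1\|+\|f_2\|\big)\le C\|P_1^*f_1+P_2^*f_2\|. \tag{3.4}$$

The proof occupies Sections 3.3–3.5. By density we may take $f_2\in C_c^\infty(B_3\times B_r)$. We set

$$E=P_1^*f_1+P_2^*f_2,\qquad\pi_i=P_if_i,\qquad f=f_1+f_2,$$

$$Z_i=\nabla_if_i-f_i\nabla_i\psi,\qquad Z=(Z_1,Z_2),\qquad\mathcal E=|Z|^2+R^2(f_1^2+f_2^2).$$

Note that $P_2f=\pi_2$. Constants that depend on $\tau$ carry the index $\tau$ until $\tau$ is fixed.

## 3.3. The commutators

**Lemma 3.4** *With $\psi_{ij}=\nabla_i\nabla_j\psi$,*

$$\begin{aligned}\|E\|^2=\int\Big\{&\pi_1^2+\pi_2^2+8\nabla^2\psi(Z,Z)+8\sum_{i,j}f_j\,\nabla_i\Delta_j\psi\cdot Z_i+\sum_{i,j}\big(2\Delta_i\Delta_j\psi-8|\psi_{ij}|^2\big)f_if_j\\&+\sum_i\big(4\nabla q\cdot\nabla_i\psi-8\operatorname{Ric}(\nabla_i\psi,\nabla_i\psi)\big)f_i^2\Big\}.\end{aligned}\tag{3.5}$$

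**Proof** We begin with the diagonal terms, omitting the index $i$. Integration by parts gives

$$\|P^*f\|^2-\|Pf\|^2=-4(Sf,Af)=\int8\nabla^2\psi(\nabla f,\nabla f)+\big(8\nabla^2\psi(\nabla\psi,\nabla\psi)-2\Delta^2\psi+4\nabla q\cdot\nabla\psi\big)f^2 .$$

This takes the form (3.5) by the following two identities, the first of which is Bochner's formula:

$$-16\int f\,\nabla^2\psi(\nabla\psi,\nabla f)=4\int f^2\Delta|\nabla\psi|^2=8\int\big(|\nabla^2\psi|^2+\nabla\psi\cdot\nabla\Delta\psi+\operatorname{Ric}(\nabla\psi,\nabla\psi)\big)f^2,$$

$$8\int f\,\nabla\Delta\psi\cdot Z=-\int\big(4\Delta^2\psi+8\nabla\psi\cdot\nabla\Delta\psi\big)f^2 .$$

For the cross term, $P_2f_1=0$ gives $(P_1^*f_1,P_2^*f_2)=([P_2,P_1^*]f_1,f_2)$. Put $k_i=e^{-\psi}f_i$, so that $Z_i=e^\psi\nabla_ik_i$, and put $\gamma=2\Delta_2\psi+4|\nabla_2\psi|^2$. Then

$$\begin{aligned}e^{-\psi}[P_2,P_1^*]f_1&=[4\nabla_2\psi\cdot\nabla_2+\gamma,\Delta_1]k_1\\&=-8\psi_{12}:\nabla_1\nabla_2k_1-4\nabla_2\Delta_1\psi\cdot\nabla_2k_1-2\nabla_1\gamma\cdot\nabla_1k_1-(\Delta_1\gamma)k_1 .\end{aligned}$$

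Multiply by $e^{2\psi}k_2$ and integrate the first two terms by parts in $y$. The terms with a factor $\nabla_2\psi$ cancel, and we are left with

$$\int8\psi_{12}(Z_1,Z_2)+4f_2\nabla_1\Delta_2\psi\cdot Z_1+4f_1\nabla_2\Delta_1\psi\cdot Z_2+\big(2\Delta_1\Delta_2\psi-8|\psi_{12}|^2\big)f_1f_2 .$$

Twice this integral is the off-diagonal part of (3.5). □

We now extract the main terms. Let $\psi^0=\Psi(t)$, $a=\Psi'/t$ and $b=\Psi''+(d-1)a$. The functions $a,b$ are constant for $t\le\nu$, and their $j$-th derivatives are $O(\langle t\rangle^{-1-j})$. We have

$$\nabla^2\psi^0=R^2\Psi''\,d\varrho^2+R^2a\,(\nabla^2\Theta-d\varrho^2),\qquad\Delta_i\psi^0=R^2b+R^2a\,(\Delta_i\Theta-d),$$

where $d\varrho^2=d\varrho\otimes d\varrho$ and $\nabla^2\Theta-d\varrho^2=\varrho\nabla^2\varrho\ge0$. The smooth functions $\Delta_i\Theta-d$ and $|\nabla_i\nabla_j\Theta|^2-d$ vanish to second order on the diagonal. Also $\nabla_i\nabla_j\varrho$ annihilates $\nabla_j\varrho$, since $|\nabla_j\varrho|=1$. It follows that

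$$\nabla_i\Delta_j\psi^0=R^3b'\,\nabla_i\varrho+O(R),\qquad\Delta_i\Delta_j\psi^0=R^4\Big(b''+\frac{d-1}tb'\Big)+O(R^2),$$

$$|\psi^0_{ij}|^2=R^4\big(\Psi''^2+(d-1)a^2\big)+O(R^2).$$

Set $X=R\,d\varrho(Z)$, $Y=R^2f$ and

$$\mathcal Q=\pi_1^2+\pi_2^2+8\Psi''X^2+8b'XY+\Big(2b''+\frac{2(d-1)}tb'-8\Psi''^2-8(d-1)a^2\Big)Y^2 .$$

Replacing $\psi^0$ by $\psi$ adds at least $8\tau|Z|^2$ to the Hessian term. It changes the other terms of (3.5) by at most $C_\tau\langle t\rangle^{-1}\mathcal E$, because $|\psi^0_{ij}|\le CR^2\langle t\rangle^{-1}$ and $\langle t\rangle\le CR$. Hence

$$\|E\|^2\ge\int\mathcal Q+8a\big(R^2\nabla^2\Theta(Z,Z)-X^2\big)+8\tau|Z|^2-\big(C+C_\tau\langle t\rangle^{-1}\big)\mathcal E. \tag{3.6}$$

## 3.4. The lower bound

The form $\mathcal Q$ is not positive, but its variables satisfy two relations.

First, $\pi_1+\pi_2-E=2(A_1f_1+A_2f_2)$, and $A_if_i=2\nabla_i\psi\cdot Z_i+(2|\nabla_i\psi|^2+\Delta_i\psi)f_i$. Thus

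$$\Xi:=\pi_1+\pi_2-4\Psi'X-2(2\Psi'^2+b)Y\quad\text{satisfies}\quad|\Xi|\le|E|+C_\tau\mathcal E^{1/2}. \tag{3.7}$$

Second, fix a smooth compactly supported function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,2]$ and $t|\chi'|\le1/4$. Take $\nu$ so large that $\chi$ is supported in $[0,\nu)$. Writing $\chi=\chi(t)$ and using $P_2f=\pi_2$, we get

$$0\le\int|\nabla_2(\chi f)+\chi f\nabla_2\psi|^2=\int-\chi^2f\pi_2+\big((2|\nabla_2\psi|^2-\Delta_2\psi+q)\chi^2+|\nabla_2\chi|^2-\nabla_2\chi^2\cdot\nabla_2\psi\big)f^2 .$$

Since $\Psi=t^2/2$ for $t\le\nu$, it follows that

$$\mathcal M:=\chi^2\big(Y\pi_2+(d-2t^2)Y^2\big)-(\chi'^2-2t\chi\chi')Y^2\quad\text{satisfies}\quad\int\mathcal M\le\frac{C_\tau}R\int_{t\le\nu}Y^2. \tag{3.8}$$

**Lemma 3.5** *If $\nu=\nu(d)$ is large, then for all $t\ge0$ and all real $\pi_1,\pi_2,X,Y$,*

$$\mathcal Q+4\mathcal M+C\langle t\rangle^{-2}\Xi^2\ge c\big(\pi_1^2+\pi_2^2+\langle t\rangle^{-2}(X^2+Y^2)\big).$$

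**Proof** Let first $t\ge\nu$, so that $\mathcal M=0$. With constants independent of $\nu$, we have $\Psi'\asymp\nu$, $\Psi''\asymp\nu^2t^{-2}$, $b\ge0$ and $|b^{(j)}|\le C\nu t^{-1-j}$. Hence

$$\mathcal Q\ge\pi_1^2+\pi_2^2+c\nu^2t^{-2}X^2-Ct^{-2}(X^2+\nu^2Y^2).$$

The definition of $\Xi$ gives $\nu^2Y^2\le C(X^2+\pi_1^2+\pi_2^2+\Xi^2)$. The claim follows for large $\nu$, which we now fix.

On the compact range $t\le\nu$, it suffices to show that $\mathcal Q+4\mathcal M$ is positive definite on the hyperplane $\Xi=0$. Here $\mathcal Q=\pi_1^2+\pi_2^2+8X^2-8dY^2$. Put $\beta=4\chi^2$ and $\gamma=2t^2+d+\beta/4$. When $\Xi=0$,

$$\pi_1^2+\Big(\pi_2+\frac\beta2Y\Big)^2+8X^2\ge2(2tX+\gamma Y)^2+8X^2\ge\frac{2\gamma^2}{1+t^2}Y^2\ge(8t^2+8d-8+2\beta)Y^2 .$$

The last step uses $\gamma=2(1+t^2)+(d-2+\beta/4)$. Since $4(\chi'^2-2t\chi\chi')\le3$, we obtain

$$\mathcal Q+4\mathcal M\ge\big((8-2\beta)(t^2-1)+\beta(d-\beta/4)-3\big)Y^2\ge5Y^2 .$$

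Indeed, either $\beta=4$, or $t\ge2$ and $0\le\beta\le4$. For $Y=0$ the form is $\pi_1^2+\pi_2^2+8X^2$. It is therefore positive definite. □

We have $\Delta_i\psi\ge0$ everywhere and $\Delta_i\psi\ge R^2$ for $t\le1$. For $t\ge1$ and $R\ge C_\tau$ we have $|\nabla_i\psi|\ge R/2$. Therefore

$$\int|Z_i|^2=\int|\nabla_if_i|^2+(|\nabla_i\psi|^2+\Delta_i\psi)f_i^2\ge\frac{R^2}4\int f_i^2,$$

and $\int\mathcal E\le5\int|Z|^2$. We fix $\tau$ so that $8\tau\int|Z|^2\ge(C+1)\int\mathcal E$, with the constant $C$ of (3.6). By (3.6)–(3.8) and Lemma 3.5, for large $R$,

$$\mathcal I:=\int\mathcal E+\pi_1^2+\pi_2^2+\langle t\rangle^{-2}\big(R^2\nabla^2\Theta(Z,Z)+R^4f^2\big)\le C\|E\|^2+C\int\langle t\rangle^{-1}\mathcal E .$$

For a large constant $T$, the part $t\ge T$ of the last integral is absorbed by $\mathcal I$. Caccioppoli's inequality in the $i$-th variable gives

$$\int_{t\le T}|Z_i|^2\le C\int_{t\le2T}\big(R^2f_i^2+R^{-2}\pi_i^2\big).$$

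Since also $f_2^2\le2f_1^2+2f^2$, we obtain, for large $R$,

$$\mathcal I\le C\|E\|^2+CR^2\int_{t\le2T}f_1^2. \tag{3.9}$$

## 3.5. End of the proof of Proposition 3.3

Suppose that (3.4) fails. Then there is a sequence along which $R\to\infty$, $R(\|f_1\|+\|f_2\|)=1$ and $\|E\|\to0$. We may assume that the conductivities converge in $C^\infty$. By (3.9), $\mathcal I$ is bounded and $R^2\int_{t\le2T}f_1^2\ge c$. The functions

$$F_R(x,z)=R^{1-d/2}f_1(x,x+z/R),$$

extended by zero, are bounded in $L^2(\mathbb R^{2d})$.

*Compactness.* We claim that $F_R$ is bounded in $H^1_{loc}$. We work on a set $\{t\le T'\}$. Caccioppoli's inequality in $y$ shows that $\nabla_2f_1$ and $R\nabla_2f$ are bounded in $L^2$ there. The first bound controls $\nabla_zF_R$.

The derivative $\partial_{x_j}F_R$ corresponds to $D_j=\partial_{x_j}+\partial_{y_j}$. In covariant components,

$$D_jf_1=(Z_1)_j-(Z_2)_j+f_1D_j\psi+\partial_{y_j}f-f\partial_{y_j}\psi .$$

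Here $D_j\psi=O(1)$, because $D_j\Theta=O(\varrho^2)$. The form $\nabla^2\Theta(Z,Z)$ is smooth and nonnegative, and it equals $|Z_1-Z_2|^2$ on the diagonal. On pairs with equal components it is nonnegative and vanishes on the diagonal, so it is $O(\varrho^2)|Z|^2$. The triangle inequality for this form then gives

$$|(Z_1)_j-(Z_2)_j|^2\le C\big(\nabla^2\Theta(Z,Z)+\varrho^2|Z|^2\big).$$

So $RD_jf_1$ is bounded in $L^2(t\le T')$, which proves the claim.

Along a subsequence, $F_R\to F$ weakly in $L^2$ and strongly in $L^2_{loc}$. The limit is nonzero and is supported in $x\in\overline B_3$. Denoting the limit metric again by $g$, we have $\psi\to\psi_\infty=\Psi(|z|_{g(x)})+2\tau\varphi(x)$. Since $P_2f_1=0$, the function $u=e^{\psi_\infty}F$ is harmonic in $z$ for the constant metric $g(x)$. Expand it into homogeneous harmonic polynomials in $z$, and let $u_n(x,z)$ be the nonzero term of lowest degree.

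*The limit equation.* Let $\phi(x,z)$ be a $g(x)$-harmonic polynomial in $z$, homogeneous of degree $n+1$, with smooth coefficients. With $\phi_R=\phi(x,R(y-x))$, the definition of $E$ gives

$$\int e^{-\psi}f_1(L_1-L_2)\phi_R+\int e^{-\psi}f\,L_2\phi_R=\int e^{-\psi}E\,\phi_R .$$

Multiply by $R^{d/2}$. The right side tends to $0$. So does the second term, because $L_2\phi_R=o(R^2)\langle z\rangle^C$ and $\mathcal I$ is bounded. Writing $\Delta_g=g^{jl}\partial_j\partial_l+b^j\partial_j$, we find $R^{-1}(L_2-L_1)\phi_R\to\mathcal T\phi$, with polynomial bounds in $z$, where

$$\mathcal T\phi=2g^{jl}\partial_{x_j}\partial_{z_l}\phi+(z\cdot\partial_xg^{jl})\,\partial_{z_j}\partial_{z_l}\phi+2b^j\partial_{z_j}\phi .$$

The polynomial $\mathcal T\phi$ has degree $n$, so it is orthogonal on spheres to the terms of $u$ of higher degree. Hence

$$\int e^{-2\psi_\infty}u_n\,\mathcal T\phi\,\det g\ dx\,dz=0\qquad\text{for all such }\phi .$$

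This is a linear first order system $\mathcal Ku_n=0$ in $x$, with smooth coefficients. Up to a nonzero factor, its principal symbol sends a harmonic polynomial $U$ of degree $n$ to the harmonic part of $(\xi\cdot z)U$.

The symbol is injective for every *complex* $\xi\ne0$. Indeed, $|z|_g^2$ is irreducible over $\mathbb C$ since $d\ge3$. If it divides $(\xi\cdot z)U$, it divides the harmonic polynomial $U$, and then $U=0$.

It follows that $u_n$ is smooth. Freezing the coefficients and using Plancherel's formula, we also get, for smooth $U$ supported in $\overline B_3$ and all $\mu\ge0$,

$$\|\nabla U\|+\mu\|U\|\le C\|e^{\mu x_1}\mathcal K(e^{-\mu x_1}U)\|+C\|U\| .$$

Taking $U=e^{\mu x_1}u_n$ with $\mu$ large gives $u_n=0$, a contradiction. □

## 3.6. Proof of Theorem 3.2

For large $t$ we have $\Psi(t)=\Psi'(\infty)t-\nu^2\log t+\text{const}$. Take $\kappa=2\nu^2$, and use Proposition 3.3 with $R$ divided by $2\Psi'(\infty)$. Then $\|u\|_x\asymp R^{d/2}\|e^{-\psi(x,\cdot)}u\|_{L^2}$. After the Liouville transform we may assume that $\mathcal H=\ker(L+Q)$, where $Q_x=e^{-\psi}Qe^\psi$ is bounded on $L^2(B_r)$ uniformly in $x$ and $R$. We may also assume that $K$ is smooth and compactly supported.

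Taking $f_1=0$ in (3.4) and localizing in $x$ gives, for each $x$ and large $R$,

$$\|Q_x^*f_2\|\le\tfrac12\|P_2^*f_2\|,\qquad f_2\in H_0^2(B_r).$$

The orthogonal decomposition $L^2=\ker P_2\oplus P_2^*H_0^2$ therefore yields a topological decomposition

$$L^2(B_r)=\ker P_2\oplus(P_2^*+Q_x^*)H_0^2 .$$

The second summand is the orthogonal complement of $e^{-\psi}\mathcal H$. So the map $u_0\mapsto\int e^{-2\psi(x,y)}u_0(y)\,(\cdot)$ is an isomorphism from $\ker L$ onto $\mathcal H^*$, and it depends smoothly on $x$. We can thus write $K(x)u=\int e^{-\psi}f_1u$, with $f_1$ as in Proposition 3.3.

For the norm dual to $\|e^{-\psi}u\|_{L^2}$, the norm of $K(x)$ is at most $\|f_1(x,\cdot)\|$. The norm of $LK(x)$ equals

$$\min_{f_2\in H_0^2}\|P_1^*f_1+(P_2^*+Q_x^*)f_2\|_{L^2(B_r)} .$$

Apply (3.4) with the minimizing $f_2$ and absorb $\|Q_x^*f_2\|\le C\|f_2\|$. This gives $R[K]\le C[L_\sigma K]$.

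Finally, the norms $|\cdot|_x$ are comparable on balls of radius $2/R$. The interior $H^2$ estimate on such balls, applied to components in an orthonormal basis, gives $[\nabla K]+R^{-1}[\nabla^2K]\le C(R[K]+R^{-1}[L_\sigma K])$. □

# 4. Choice of the coordinates

Replacing $\mathcal B$ by its closure, we assume that it is compact in $C^\infty$.

**Lemma 4.1** *There are $m_0$ and $c>0$ such that, for $\sigma_0\in\mathcal B$, $x\in\overline B_3$, every trace-free symmetric matrix $\beta$ and every vector $\gamma$,*

$$\sum_i\big|\beta:\nabla^2u_{p_i}[\sigma_0](x)+\gamma\cdot\nabla u_{p_i}[\sigma_0](x)\big|^2\ge c\big(|\beta|^2+|\gamma|^2\big). \tag{4.1}$$

**Proof** By compactness in $(\sigma_0,x,\beta,\gamma)$, it suffices to show that $(\beta,\gamma)=0$ if $\ell(u)=\beta:\nabla^2u(x)+\gamma\cdot\nabla u(x)$ vanishes on all the $u_p[\sigma_0]$. Harmonic polynomials are dense among boundary values on $\partial B_5$. By the Runge approximation theorem (see [13]), $\ell$ then vanishes on every solution defined near $x$.

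Let $q$ be a quadratic polynomial with $L_{\sigma_0}q(x)=0$. Let $u$ be the solution in the ball of radius $\rho$ about $x$ with boundary values $q$. By Schauder estimates, the 2-jet of $u-q$ at $x$ is $O(\rho)$. Hence $\ell(q)=0$. It follows that $(\beta,\gamma)$ is a multiple of $(\sigma_0(x),\operatorname{div}\sigma_0(x))$. The multiple is zero because $\beta$ is trace-free. □

We use the following result.

**Uniqueness theorem** ([21, Corollary 1.2]; see also [7]) *If two smooth metrics on a compact connected manifold with boundary, of dimension at least three, have the same Dirichlet energies for all smooth boundary values, then they are isometric by a smooth diffeomorphism that fixes the boundary pointwise.*

It applies to conductivities through the metric $(\det\sigma)^{1/(d-2)}\sigma^{-1}$.

**Proposition 4.2** *There are a bounded family $\mathcal B'\supset\mathcal B$ and a set $\mathcal D'\subset\mathcal D$, whose elements and their inverses have uniformly bounded derivatives of each order, with the following property. For each $\varepsilon_0>0$ there is $\varepsilon_1>0$ such that, if $\sigma_0,\sigma\in\mathcal B$ satisfy*

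$$\|\Lambda[\sigma]-\Lambda[\sigma_0]\|\le\varepsilon_1\qquad\text{or}\qquad h+\|\Lambda_h[\sigma]-\Lambda_h[\sigma_0]\|_h\le\varepsilon_1,$$

*then for some $\Phi\in\mathcal D'$ the conductivity $\hat\sigma=\Phi^*\sigma$ lies in $\mathcal B'$, satisfies $\|\hat\sigma-\sigma_0\|_{C^3}\le\varepsilon_0$, and*

$$\mathcal G\big(z-\operatorname{Ext}(z|_\Sigma)\big)=0\ \text{ in }\Omega,\qquad\text{where }z=u[\hat\sigma]-u[\sigma_0]. \tag{4.2}$$

**Proof** Let $\mathcal D_0$ be the set of $\Phi\in\mathcal D$ that transform some element of $\mathcal B$ into another. These maps are isometries between metrics of a bounded family. Their first derivatives are therefore bounded, and the transformation law of the Christoffel symbols bounds the higher ones.

Consider sequences $\sigma_0,\sigma$ satisfying the hypothesis with $\varepsilon_1\to0$, and extract limits in $\mathcal B$. The limits have the same Dirichlet energies on $B_3$. In the discrete case, to see this, minimize the energy on $B_3$ over the nodal interpolant of a smooth function plus the elements of $W_h$ supported in $\overline B_3$. The minimum depends on the conductivity only through $\Lambda_h$. The two minima thus differ by $O(\varepsilon_1)$, and they converge to the continuous energies.

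By the uniqueness theorem, the limits differ by an isometry fixing $\partial B_3$. It preserves the inward normal geodesics, so it is the identity on $\Sigma$ and defines an element of $\mathcal D_0$. Hence, for $\varepsilon_1$ small, some $\Phi_0\in\mathcal D_0$ makes $\sigma'=\Phi_0^*\sigma$ as close to $\sigma_0$ as we wish in any given $C^j$.

Set $u'=u[\sigma_0]+\operatorname{Ext}((u[\sigma']-u[\sigma_0])|_\Sigma)$ and

$$H(x,y)=\sum_i\big(u_{p_i}[\sigma'](y)-u'_{p_i}(x)\big)\nabla u_{p_i}[\sigma_0](x),\qquad x\in\overline B_2 .$$

If $\sigma'=\sigma_0$, then $H(x,x)=0$, and $\partial_yH(x,x)\ge cI$ by (4.1). For $\sigma'$ close to $\sigma_0$, the implicit function theorem gives a unique $\Phi_1(x)$ near $x$ with $H(x,\Phi_1(x))=0$. The map $\Phi_1$ is bounded in every $C^j$ and is close to the identity in $C^4$. It is the identity outside $\Omega$, where $H(x,x)=0$. Since $u[\Phi_1^*\sigma']=u[\sigma']\circ\Phi_1$ and $z_{\mathbf 1}=0$, the map $\Phi=\Phi_0\circ\Phi_1$ satisfies (4.2). □

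From now on, $\lambda$ is given by Lemma 3.1 for the family $\mathcal B'$.

**Lemma 4.3** *Let $\sigma_0\in\mathcal B$ and $\sigma\in\mathcal B'$, with $\|\sigma-\sigma_0\|_{C^3}$ small, and let $u=u[\sigma]$.*

*(i) Let $x\in\Omega$, and let $v$ be a field with $|v_p(x)|\le M(\|u_p\|_x+R^{-2}|p|)$ for all $p\in\mathcal P_{m_0}$. Then $|v_{p_i}(x)|\le C(|\mathcal Gv(x)|+R^{-2}M)$ for all $i$.*

*(ii) If $\eta\in H^1$ is a symmetric matrix field supported in $\overline B_2$, then $\|\eta\|_{H^{-2}}\le C\sum_i\|L_\eta u_{p_i}\|_{H^{-2}}$.*

**Proof** (i) Put $q_0=\mathbf 1$ and $q_j=\sum_i\partial_ju_{p_i}[\sigma_0](x)\,p_i$. The numbers $v_{q_j}(x)$ are the components of $\mathcal Gv(x)$. By (4.1), the 1-jets of $u_{q_0},\dots,u_{q_d}$ at $x$ form a uniformly nondegenerate basis. So $p_i=\sum c_jq_j+q$, with bounded $c_j$ and $|u_q(y)|\le C|y-x|^2$. Then $\|u_q\|_x\le CR^{-2}$, and (i) follows.

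(ii) Put $\xi=\operatorname{tr}\eta/\operatorname{tr}\sigma$, $\beta=\eta-\xi\sigma$ and $\gamma=\operatorname{div}\eta-\xi\operatorname{div}\sigma$. Then $L_\eta u_p=\beta:\nabla^2u_p+\gamma\cdot\nabla u_p$. Inequality (4.1) persists for $\sigma$. So $\beta$ and $\gamma$ are combinations of the $L_\eta u_{p_i}$ with smooth bounded coefficients, and their $H^{-2}$ norms are bounded as required. Finally $\sigma\nabla\xi=\gamma-\operatorname{div}\beta$, and $\|\xi\|_{H^{-2}}\le C\|\nabla\xi\|_{H^{-3}}$ because $\xi$ is supported in $\overline B_2$. □

# 5. Stability estimate

## 5.1. Weighted Galerkin estimates

Call a bounded function $\phi$ *admissible* if its Lipschitz constant is at most $C_0R$, where $C_0$ is fixed. For $j=0,1,2$ set

$$\|f\|_{\phi,j}=\sum_{i\le j}R^{-i}\|e^\phi\nabla^if\|_{L^2(\mathbb R^d)},$$

and let $\|\cdot\|_{\phi,-1}$ be the norm dual to $\|\cdot\|_{-\phi,1}$. Let $G=(\mu^2-L_\sigma)^{-1}$ on $\mathbb R^d$, let $G_h$ be its Galerkin approximation in $W_h$, and set $T=\mu^2(G_h-G)$. The next lemma is of the same kind as the weighted estimates of [17].

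**Lemma 5.1** *Let $\mu/R$ be a large constant and let $Rh$ be small. For every admissible $\phi$,*

$$\|\mu^2Gf\|_{\phi,1}+\|\mu^2G_hf\|_{\phi,1}\le C\|f\|_{\phi,-1},\qquad\|Tf\|_{\phi,0}\le CRh\|f\|_{\phi,-1}.$$

**Proof** For $U\in W_h$, let $U^*$ be the nodal interpolant of $e^{2\phi}U$. On a simplex of diameter $h'$, the function $e^{2\phi}$ is constant up to a factor $1+O(Rh')$. The inverse inequality therefore gives, in $L^2$,

$$\|e^{-\phi}(\nabla U^*-e^{2\phi}\nabla U)\|+h^{-1}\|e^{-\phi}(U^*-e^{2\phi}U)\|\le CR\|e^\phi U\| .$$

Hence $\int\sigma\nabla U\cdot\nabla U^*+\mu^2UU^*\ge cR^2\|U\|_{\phi,1}^2$ and $\|U^*\|_{-\phi,1}\le C\|U\|_{\phi,1}$. This bounds $G_h$. Testing with $e^{2\phi}U$ itself bounds $G$.

In particular, the Ritz projection $G_h(\mu^2-L_\sigma)$ is bounded for $\|\cdot\|_{\phi,1}$. Interior estimates at scale $1/R$ give $\|\mu^2Gf\|_{\phi,2}\le C\|f\|_{\phi,0}$. Comparing with the Scott–Zhang interpolant, which is local, we get $\|Tf\|_{\phi,1}\le CRh\|f\|_{\phi,0}$. Since $T$ is symmetric, the last estimate of the lemma follows by duality. □

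## 5.2. Comparison of the discrete solutions

Let $\sigma_1,\sigma_2,\delta$ be as in Theorem 2.1. We may assume that $h$ and $\delta$ are small, since otherwise (2.1) holds with $\Phi$ the identity. Apply Proposition 4.2 with $\sigma_0=\sigma_1$ and $\sigma=\sigma_2$. Set $\hat\sigma=\Phi^*\sigma_2$ and $\eta=\hat\sigma-\sigma_1$. In this section the indices $1,2$ refer to the two conductivities, and the norms $\|\cdot\|_x$ are those of $\sigma_1$, with $r=4$.

**Proposition 5.2** *There are $a=a(d)$ and $C_1$ such that the following holds for large $R$, with $\varepsilon=h+e^{C_1R}\delta+e^{-R}$. If $\|\eta\|_{L^\infty}+\varepsilon\le R^{-a}$, then*

$$\|\eta\|_{L^\infty}\le R^a\varepsilon+C_nR^{-n}\qquad\text{for every }n. \tag{5.1}$$

**Proof** Below, $a'$ denotes various exponents depending only on $d$, and $a$ is taken larger than all of them.

For $x\in B_3$, extend $\frac12\log\big(R^dw(R\varrho(x,\cdot))\big)$ from $B_4$ to a function $\phi_x$ on $\mathbb R^d$ with the same bound and Lipschitz constant. We choose $C_0$ so that $\phi_x$ and $\phi_x\circ\Phi^{-1}$ are admissible.

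*Step 1: a perturbed equation that produces discrete solutions.* Let $\chi\in C_c^\infty(B_4)$ be equal to $1$ on $B_3$. For $v\in L^2(B_4)$ define

$$\zeta=(1-\chi T_1)^{-1}\big(\chi v-\mu^{-2}[L_1,\chi]v\big),\qquad Qv=\mu^2(T_1\zeta)|_{B_4}.$$

By Lemma 5.1, $\|\zeta\|_{\phi_x,-1}\le C\|v\|_x$. Moreover $Q$ has norm at most $CR^3h\le1$, for each $\|\cdot\|_x$ and on $L^2(B_4)$. So Theorem 3.2 applies to $\mathcal H=\ker(L_1+Q)$. For a quantity $F$ depending linearly on $v\in\mathcal H$, we write

$$|||F|||_j=\sup_{x\in B_3}\ \sup_{v\in\mathcal H}\frac{\|F(v)\|_{\phi_x,j}}{\|v\|_x}.$$

If $v\in\mathcal H$, then $(\mu^2-L_1)(\chi v)=\mu^2\zeta$. Hence

$$U:=\mu^2G_{1,h}\zeta=\chi v+T_1\zeta,\qquad|||U|||_1+|||\chi v|||_1\le C .$$

By the definition of $\zeta$, we have $\zeta=U$ on $B_3$. Thus $U$ is a discrete solution for $\sigma_1$ in $\Omega_h$.

*Step 2: the second conductivity.* Let $U'=U^{\sigma_2}$. For $V\in W_h$,

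$$\int(\sigma_2\nabla U'-\sigma_1\nabla U)\cdot\nabla V=\langle(\Lambda_h[\sigma_2]-\Lambda_h[\sigma_1])U,V\rangle=:\langle\xi,V\rangle .$$

Extend $\xi$ to $H^1(\Omega_h)$ by orthogonal projection. It becomes a distribution supported in $\overline\Omega_h$, with $\|\xi\|_{H^{-1}}\le\delta\|U\|_{H^1(\Omega_h)}$. For $C_1$ large, $|||\xi\circ\Phi|||_{-1}\le\varepsilon$. Put

$$\zeta'=U'+(\zeta-U)+\mu^{-2}\xi,\qquad v'=\mu^2G_2\zeta',\qquad e=v'\circ\Phi-\chi v .$$

Then $U'=\mu^2G_{2,h}\zeta'=v'+T_2\zeta'$. We have $L_1(\chi v)=\mu^2(\chi v-\zeta)$ and $L_2v'=\mu^2(v'-\zeta')$, and $\Phi$ is the identity on the support of $\zeta-U$. It follows that

$$L_1e+L_\eta(v'\circ\Phi)=L_{\hat\sigma}e+L_\eta v=\rho,\qquad\rho:=\mu^2T_1\zeta-\det(D\Phi)\,(\mu^2T_2\zeta'+\xi)\circ\Phi, \tag{5.2}$$

$$e=T_1\zeta-T_2\zeta'\qquad\text{outside }B_{1+h}. \tag{5.3}$$

Let $M=1+|||e|||_0$, which is finite. From $(1-T_2)\zeta'=v'+\zeta-U+\mu^{-2}\xi$ and Lemma 5.1, we get $|||\zeta'\circ\Phi|||_{-1}\le CM$, and then $|||v'\circ\Phi|||_1\le CM$. With $\beta=\|\eta\|_{L^\infty}+R\varepsilon$, (5.2) and (5.3) give

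$$R^{-2}|||L_1e|||_{-1}+|||1_{\mathbb R^d\setminus B_2}\,e|||_0\le C\beta M. \tag{5.4}$$

*Step 3: the Carleman estimate.* Let $S=\exp(R^{-2}L_1)$. The kernel of $e^{tL_1}$, $0<t\le1$, satisfies the classical Gaussian bounds: its derivatives of total order $j$ are bounded by $C_jt^{-(d+j)/2}e^{-c|x-y|^2/t}$. Since $1-S=-\int_0^{R^{-2}}e^{tL_1}L_1\,dt$, these bounds imply, for admissible $\phi$,

$$|\nabla^jSf(x)|\le CR^j\|f\|_{\phi_x,-1},\qquad\|Sf\|_{\phi,0}\le C\|f\|_{\phi,0},\qquad\|(1-S)f\|_{\phi,0}\le CR^{-2}\|L_1f\|_{\phi,-1}. \tag{5.5}$$

They also show that the part of $S$ acting from $B_2$ to the complement of $B_{5/2}$ is $O(e^{-cR^2})$ in these norms.

Let $\chi_0\in C_c^\infty(B_3)$ be equal to $1$ on $B_{5/2}$, and define $K(x)v=\chi_0(x)\,Se(x)$. Then $L_1K=\chi_0SL_1e+[L_1,\chi_0]Se$. By (5.4) and (5.5), $[L_1K]\le CR^2\beta M$. Theorem 3.2 gives $[K]\le CR\beta M$.

Now $e=Kv+(1-\chi_0)Se+(1-S)e$. By (3.2), (5.4) and (5.5),

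$$M\le1+CR^{\kappa+d/2+1}\beta M .$$

For $a$ large this forces $M\le2$, and so

$$[K]\le CR\big(\|\eta\|_{L^\infty}+R\varepsilon\big). \tag{5.6}$$

*Step 4: low degree voltages.* Let $u=u[\sigma_1]$ and $p\in\mathcal P_{m_0}$, $|p|\le1$. Since $Q$ is small on $L^2$, we can solve $(L_1+Q)(v_p-u_p)=-Qu_p$ in $H_0^1(B_4)$. This gives $v_p\in\mathcal H$, linear in $p$, with $\|v_p-u_p\|_{H^1}\le CR^3h$. In particular $\|v_p\|_x\le\|u_p\|_x+R^{-2}|p|$. Let $e_p=e(v_p)$.

We have $\|U'\|_{H^1}\le C\|U\|_{H^1}$. Lemma 5.1 with $\phi=0$ and (5.3) therefore give, for $v=v_p$,

$$\|\rho\|_{H^{-1}}+\|e_p\|_{L^2(\mathbb R^d\setminus B_{1+h})}\le R^{a'}\varepsilon .$$

The function $z_p=u_p[\hat\sigma]-u_p\in H_0^1(B_5)$ solves $L_{\hat\sigma}z_p=-L_\eta u_p$. Comparing with (5.2), we obtain

$$\|\chi_0e_p-z_p\|_{H^1(B_5)}\le R^{a'}\varepsilon. \tag{5.7}$$

So $z_p$ is $O(R^{a'}\varepsilon)$ in $L^2(B_5\setminus B_{1+h})$. Since $|z_p(x)-z_p((1+h)x)|\le Ch$, the same holds in $L^2(\Sigma)$. By (4.2), $\|\mathcal Gz\|_{L^2(\Omega)}\le R^{a'}\varepsilon$.

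By (5.7), $v_p+e_p$ is bounded in $H^1(\Omega)$. So (5.2) gives $\|L_1e_p\|_{H^{-1}}\le C\|\eta\|_{L^\infty}+R^{a'}\varepsilon$. Using (5.5) with $\phi=0$ and (5.7), we get

$$\|Kv_p-z_p\|_{L^2(\Omega)}\le CR^{-1}\|\eta\|_{L^\infty}+R^{a'}\varepsilon .$$

Apply Lemma 4.3(i) to the field $p\mapsto Kv_p$, with the constant $|K(x)|_x$, and integrate over $\Omega$. By (5.6), $\|z_p\|_{L^2(B_3)}\le CR^{-1}\|\eta\|_{L^\infty}+R^{a'}\varepsilon$. Since $L_\eta u_p=-L_{\hat\sigma}z_p$, Lemma 4.3(ii) gives

$$\|\eta\|_{H^{-2}}\le CR^{-1}\|\eta\|_{L^\infty}+R^{a'}\varepsilon .$$

Finally, $\eta$ is bounded in every Sobolev space. By interpolation, $\|\eta\|_{L^\infty}\le cR\|\eta\|_{H^{-2}}+C_{c,n}R^{-n}$ for every $c>0$ and every $n$. Choosing $c$ small gives (5.1). □

## 5.3. Proof of Theorem 2.1

Let $\gamma=\min\{(1-\theta)/a,\,1/(3a)\}$, and let $R_*$ be the integer part of $\min\{h^{-\gamma},|\log\delta|/(2C_1)\}$. For $R\le R_*$ we have $\varepsilon\le R^{-3a}+e^{-C_1R}+e^{-R}$. By (5.1) with $n=a+1$, there is a fixed integer $R_1$ such that

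$$\|\eta\|_{L^\infty}\le\tfrac12R^{-a}\quad\Longrightarrow\quad\|\eta\|_{L^\infty}\le\tfrac12(R+1)^{-a},\qquad R_1\le R\le R_* .$$

For small $h$ and $\delta$ we have $R_*\ge R_1$, and Proposition 4.2 gives $\|\eta\|_{L^\infty}\le\frac12R_1^{-a}$. By induction, Proposition 5.2 applies with $R=R_*$. It yields $\|\eta\|_{L^\infty}\le h^\theta+C_nR_*^{-n}$ for every $n$. Taking $n\ge\max\{k,1/\gamma\}$ proves (2.1). □

# 6. Convergence of the discrete inverse problems

Fix an integer $s$ with $(s+2)/6\ge\max\{k,\kappa+d+2\}$. We shall choose $R_0\ge m_0$, and after it $m_1$ and the number $\varepsilon_0$ of Proposition 4.2. We then take $\mathcal F$ so that its DtN maps are $\varepsilon_1/3$-dense among those of $\mathcal B$. For $\delta\le\varepsilon_1/3$, the initial guess satisfies $\|\Lambda[\sigma_0]-\Lambda[\sigma]\|\le\varepsilon_1$.

We may therefore replace $\sigma$ by the conductivity $\Phi^*\sigma$ of Proposition 4.2, which has the same data. With $u=u[\sigma]$, (4.2) and (2.3) give

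$$\|\sigma-\sigma_0\|_{C^3}\le\varepsilon_0,\qquad\|\mathcal G(u-u^\sharp)\|_{L^2(\Omega)}\le C\delta. \tag{6.1}$$

Let $\|\cdot\|_{x,R}$ be the norm of Section 3.1 with $r=r_R$, and let $\mathcal H_R$ be the kernel of $L_\sigma$ in $L^2(B_{r_R})$. For a field $v$ and a set $X\subset B_3$, we write

$$[v]_{R,X}^2=\int_X\ \sup_{p\in\mathcal P_m}\frac{v_p(x)^2}{\|u_p\|_{x,R}^2}\,dx .$$

## 6.1. Truncation of the voltages

**Lemma 6.1** *For $R_0\le R\le N$ there is a linear map $\Pi:\mathcal H_{R+1}\to\mathcal P_m$ such that $\Pi u_p=p$ and $\|u_{\Pi U}\|_{x,R}\le C\|U\|_{x,R+1}$ for all $x\in B_3$. Moreover $\|p\|_{L^2(B_4)}\le C\|u_p\|_{L^2(B_4)}$.*

**Proof** Let $r=r_R$, $r'=r_{R+1}$ and $U\in\mathcal H_{R+1}$. Let $V\in H_0^1(B_5)$ solve $\Delta V=-L_{\sigma-I}U$. Then $q=U-V$ is harmonic in $B_{r'}$. By Caccioppoli's inequality, $\|V\|_{H^1}\le C\|U\|_{L^2(B_2)}$. If $U=u_p$, then $q=p$, which gives the last assertion.

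Let $\Pi U$ be the Taylor polynomial of $q$ of degree $m$. Since $L_\sigma V=-L_{\sigma-I}q$, we have $U-u_{\Pi U}=q-\Pi U+V'$, where $V'\in H_0^1(B_5)$ solves $L_\sigma V'=-L_{\sigma-I}(q-\Pi U)$. By orthogonality of homogeneous harmonic polynomials,

$$\|U-u_{\Pi U}\|_{L^2(B_r)}\le C\|q-\Pi U\|_{L^2(B_r)}\le C(r/r')^m\|U\|_{L^2(B_{r'})}\le Ce^{-cN^2}\|U\|_{L^2(B_{r'})}.$$

Passing to the weighted norms costs only a factor $e^{CN}$. □

## 6.2. The linearized estimate

**Proposition 6.2** *Let $R_0$ be large, $R_0\le R\le N$ and $\|\sigma^\flat-\sigma\|_{C^1}\le R^{-2}$. Let $e$ be a field in $H^2(B_3)$, and let $\eta\in H^s$ be symmetric and supported in $\overline B_2$. Set*

$$\mathcal J=[L_{\sigma^\flat}e+L_\eta u]_{R,B_3}+[e]_{R,\Sigma}+[\nabla e]_{R,\Sigma}+\|\mathcal Ge\|_{L^2(\Omega)}+\alpha_R\|\eta\|_{H^s}.$$

*Then*

$$\|\eta\|_{C^1}+\sum_{j\le2}[\nabla^je]_{R+1,B_2}\le CR^{d+1}\mathcal J. \tag{6.2}$$

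**Proof** With $\chi_0$ as in Section 5, define $K(x)U=\chi_0(x)e_{\Pi U}(x)$ for $U\in\mathcal H_{R+1}$. By (3.1), $[L_\eta u]_{R,B_3}\le CR^2\|\eta\|_{H^1}$. The commutator with $\chi_0$ is supported in $\Sigma$. Lemma 6.1 thus gives

$$[L_{\sigma^\flat}K]\le C(\mathcal J+R^2\|\eta\|_{H^1}).$$

Apply Theorem 3.2 with $Q=0$ and parameter $R+1$. The term $L_{\sigma^\flat-\sigma}K$ is absorbed. Since $\Pi u_p=p$, we obtain

$$\sum_{j\le2}R^{1-j}[\nabla^je]_{R+1,B_2}\le C(\mathcal J+R^2\|\eta\|_{H^1}). \tag{6.3}$$

Note that $\|u_{p_i}\|_{x,R}\le C$. Lemma 4.3(i) and (6.3) give $\|e_{p_i}\|_{L^2(B_3)}\le C(\mathcal J+R^{-1}\|\eta\|_{H^1})$. Also $\|L_{\sigma^\flat}e_{p_i}+L_\eta u_{p_i}\|_{L^2(B_3)}\le C\mathcal J$. By Lemma 4.3(ii),

$$\|\eta\|_{H^{-2}}\le C(\mathcal J+R^{-1}\|\eta\|_{H^1}).$$

Splitting the frequencies at $cR^{1/3}$ gives, for $-2\le j\le s$,

$$\|\eta\|_{H^j}\le R^{(j+2)/3}\big(c^{j+2}\|\eta\|_{H^{-2}}+c^{j-s}\alpha_R\|\eta\|_{H^s}\big).$$

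Taking $j=1$ and $c$ small, we get $\|\eta\|_{H^{-2}}\le C\mathcal J$. Hence $\|\eta\|_{H^j}\le CR^{(j+2)/3}\mathcal J$. Now (6.2) follows from (6.3) and the embedding $H^d\subset C^1$. □

## 6.3. Proof of Theorem 2.2

Put $\eta^R=\sigma^R-\sigma$ and $e^R=v^R-u$. We prove by induction that

$$\|\eta^R\|_{C^1}+\sum_{j\le2}[\nabla^je^R]_{R,B_2}\le\alpha_R^{1/2},\qquad R_0\le R\le N+1. \tag{6.4}$$

For $R=N+1$ this gives (2.7). Assume that (6.4) holds for some $R\le N$, and recall that $\alpha_R^{1/2}\le R^{-\kappa-d-2}$.

*The weights of the scheme are equivalent to the exact ones.* The matrix $\sigma^R$ is positive definite, and $|\varrho_{\sigma^R}-\varrho_\sigma|\le CR^{-2}$ on $B_5\times B_5$. By (3.2), (6.4) and (2.3),

$$\|\bar v_p-u_p\|_{x,R}\le C\big(R^{\kappa+d/2}\alpha_R^{1/2}+e^{CR}\delta\big)\|u_p\|_{x,R}\le\tfrac12\|u_p\|_{x,R}.$$

Hence $\Gamma(x)$ is invertible, and $\int_X|v|_\Gamma^2\asymp[v]_{R,X}^2$ for every field $v$. The functional $J_R$ is a nonnegative quadratic function on a finite-dimensional affine space, so it has a minimizer.

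*The noise is negligible.* Sum the square of (2.3) over a basis of $\mathcal P_m$ that is orthonormal for $\|u_p\|_{L^2(B_4)}$. If the constant in the condition $\delta\le e^{-CN}$ is large, this gives

$$[\tilde u-u]_{R,\Sigma}+[\nabla(\tilde u-u)]_{R,\Sigma}\le C(\dim\mathcal P_m)^{1/2}e^{CR}\delta\le\alpha_R. \tag{6.5}$$

*The minimum is small.* For a pair $(\sigma',v)=(\sigma+\eta,u+e)$, the residual in (2.6) is

$$L_{\sigma^R}v+L_{\sigma'-\sigma^R}v^R=L_{\sigma^R}e+L_\eta u+L_{\eta-\eta^R}\,e^R. \tag{6.6}$$

The last term is supported in $\overline B_2$, and by (6.4)

$$[L_{\eta-\eta^R}\,e^R]_{R,B_3}\le C\big(\alpha_R^{1/2}\|\eta\|_{C^1}+\alpha_R\big). \tag{6.7}$$

Consider the pair $\sigma'=I+I_h(\sigma-I)$, $v=I_hu$. By (2.2), $\|\sigma'-I\|_{H^s}\le C$. By (2.2) and (3.1),

$$R^2\|\eta\|_{C^1}+\sum_{j\le2}[\nabla^je]_{R,B_3}\le Ch^{s-2}R^s\le CN^{4-s}\le C\alpha_R .$$

This is where the locality of the discretization error is used. Together with (6.1) and (6.5)–(6.7), it shows that $\min J_R\le C\alpha_R^2$.

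*The induction step.* Let now $(\eta,e)=(\eta^{R+1},e^{R+1})$ and $\sigma^\flat=\sigma^R$. The bound on $\min J_R$, together with (6.1) and (6.5)–(6.7), gives

$$\mathcal J\le C\alpha_R+C\alpha_R^{1/2}\|\eta\|_{C^1}.$$

In (6.2) the last term is absorbed, since $R^{d+1}\alpha_R^{1/2}\le1/R$. So the left side of (6.2) is at most $CR^{d+1}\alpha_R$. This is at most $\alpha_{R+1}^{1/2}$ if $R_0$ is large. The choice of $R_0$ does not depend on $N$, $m_1$ or $\varepsilon_0$.

*The initial step.* We have

$$e_p^{R_0}=\big(u_{p'}[\sigma_0]-u_{p'}[\sigma]\big)-\big(u_{p-p'}[\sigma]-(p-p')\big).$$

Both brackets vanish on $\partial B_5$ and solve elliptic equations with sources supported in $\overline\Omega$. Also $\|p-p'\|_{L^2(B_2)}\le2^{-m_1}\|p\|_{L^2(B_4)}$. Elliptic estimates, (6.1) and Lemma 6.1 give

$$\|e_p^{R_0}\|_{C^2(\overline B_2)}\le C(\varepsilon_0+2^{-m_1})\|p\|_{L^2(B_4)}\le Ce^{CR_0}(\varepsilon_0+2^{-m_1})\|u_p\|_{x,R_0}.$$

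Thus (6.4) holds for $R=R_0$ if $\varepsilon_0$ is small and $m_1$ is large. □

# 7. Conclusion

For smooth anisotropic conductivities, the exponential ill-posedness of the Calderón problem dictates the precision required of the data, but it does not force an exponentially fine mesh. Several questions remain.

1. **Unknown boundary values.** We assumed that the conductivity extends smoothly by the identity outside a ball. For exact continuous data, a smooth conductivity on a smooth bounded domain reduces to this case, since its Taylor series in boundary normal coordinates is given by the DtN map [15]. We have not quantified this reduction for noisy or discrete data.

2. **Regularity and constants.** The proofs use many derivatives, and compactness enters in Sections 3.5 and 4. We therefore have no explicit values for the constants or for the size of $\mathcal F$.

3. **Implementation.** Theorem 2.2 counts least-squares problems and their unknowns, and assumes that the integrals in (2.6) are computed exactly. The proof needs the matrices $\Gamma(x)$ only up to bounded factors as quadratic forms, but we have not analysed quadrature or rounding.

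4. **The remainder.** We do not know the best exponent of $h$ in (2.1), nor on which meshes the remainder can be removed.
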